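# The sharp Keller–Osserman estimate for quasilinear equations: Wiener criterion, removable sets and measure data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to multiplicative constants, the maximal solution of $\operatorname{div}A(x,\nabla u)=f(u)$ in an arbitrary open subset of $\mathbb R^n$. The operator is of $p$-Laplace type with measurable coefficients, and $f$ is power-like. We deduce a necessary and sufficient Wiener criterion for boundary blow-up and a characterization of removable sets. For $-\Delta_pu+|u|^{q-1}u=\mu$ we also characterize the admissible measures. This extends the theorems of Baras–Pierre, Labutin and Marcus–Véron from the Laplacian to all $1<p<n$.

## 1. Introduction

Keller [Ke] and Osserman [Os] discovered that strong absorption bounds solutions independently of their boundary values. Kon'kov [Ko] proved estimates of this kind in unbounded open sets for inequalities of the form
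$$\operatorname{div}A(x,\nabla u)+b|\nabla u|^{p-1}\ge f(u)\quad\text{in }\Omega, \tag{1.1}$$
allowing weights and general $f$, for solutions vanishing on $\partial\Omega$. These estimates do not reflect the size of $\mathbb R^n\setminus\Omega$.

We ask for the best universal bound in a given open set. For $b=0$ this bound is the maximal solution of
$$\operatorname{div}A(x,\nabla u)=f(u). \tag{1.2}$$
It decides which singularities are removable. It also decides whether there is a *large solution*, that is, one tending to $+\infty$ at every point of $\partial\Omega$.

### Previous results

Consider the model equation
$$\Delta_pu=|u|^{q-1}u,\qquad 1<p<n,\quad q>p-1. \tag{1.3}$$
Put $s=q/(q-p+1)$, and let $C_{p,s}$ be the Bessel capacity of order $p$ and exponent $s$.

For $p=2$ the answers are known.

- Baras and Pierre [BP] proved that the removable sets are those of zero $C_{2,s}$-capacity. They also proved that a measure is an admissible right-hand side exactly when it vanishes on these sets.
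- Labutin [La] proved the Wiener criterion for large solutions, after Dhersin and Le Gall [DL] had treated $q=2$.
- Marcus and Véron [MV] proved two-sided capacitary estimates for the maximal solution.

For $p\ne2$, the best results known to me are partial.

- Bidaut-Véron [BV] proved removability, and a necessary condition on measures, with a loss in the exponent ($s+\varepsilon$ in place of $s$).
- Bidaut-Véron, Nguyen and Véron [BNV] proved that measures vanishing on sets of zero $C_{p,s}$-capacity are admissible.
- Nguyen and Véron [NV] gave a sufficient Wiener test for large solutions, using the capacity attached to a larger exponent $q_1>nq/p$.

The proofs for $p=2$ integrate by parts twice and use that a sum of nonnegative solutions is a supersolution. Neither tool is available for $p\neq2$.

### Setting

Throughout, $1<p<n$, and $A:\mathbb R^n\times\mathbb R^n\to\mathbb R^n$ is a Carathéodory function with
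$$A(x,\xi)\cdot\xi\ge\Lambda^{-1}|\xi|^p,\qquad |A(x,\xi)|\le\Lambda|\xi|^{p-1}.$$
The function $f$ is odd and positive on $(0,\infty)$, and for some $p-1<q\le Q<\infty$,
$$\tau^qf(t)\le f(\tau t)\le\tau^Qf(t)\qquad(t>0,\ \tau\ge1). \tag{1.4}$$
This includes sums of powers and $t^q\log^a(1+t)$ with $a\ge0$. It excludes exponentials and the borderline growth $t^{p-1}\log^a t$. Constants $c,C$ depend only on $n,p,q,Q,\Lambda$ unless indicated otherwise.

A *subsolution* is a nonnegative $u\in W^{1,p}_{\rm loc}(\Omega)\cap L^\infty_{\rm loc}(\Omega)$ satisfying (1.1) weakly. Here $b\ge0$ is a constant, which covers bounded coefficients $b(x)$. A *solution* is a weak solution of (1.2) in the same space, of any sign. Solutions are continuous [Se]. No boundary condition is imposed.

Let $\kappa$ be the inverse of $t\mapsto f(t)/t^{p-1}$ on $(0,\infty)$, and put
$$\Psi(\lambda)=\int_0^\lambda\kappa(t)^{p-1}dt,\qquad I\phi(x)=\int|x-y|^{p-n}\phi(y)\,dy .$$
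For a compact subset $K$ of a ball $B$, let
$$\operatorname{cap}(K;B)=\inf\Big\{\int\Psi(\phi):\ \phi\ge0,\ \phi=0\text{ off }B,\ I\phi\ge1\text{ on }K\Big\}.$$
For a closed set $F$, define
$$w_F(x,r)=\left(\frac{\operatorname{cap}(F\cap\overline B(x,r);B(x,2r))}{r^{n-p}}\right)^{\frac1{p-1}},\qquad W_F^R(x)=\int_0^Rw_F(x,r)\frac{dr}r,$$
and write $W_F=W_F^\infty$. A compact set $K$ is *null* if $w_K\equiv0$.

### New results

Let $\Omega\subset\mathbb R^n$ be any open set, and let $F=\mathbb R^n\setminus\Omega$.

**Theorem A.** *Let $u$ be a subsolution in $\Omega$, and let $R>0$ satisfy $bR\le1$. At every Lebesgue point $x\in\Omega$,*
$$u(x)\le C\big(\kappa(R^{-p})+W_F^R(x)\big).$$
*For $x\in\partial\Omega$, the same bound holds for $\operatorname{ess\,liminf}_{\Omega\ni y\to x}u(y)$.*

In Theorems B–E we take $b=0$. We also make the standard assumptions of [HKM]: $A(x,\cdot)$ is strictly monotone, and $A(x,t\xi)=|t|^{p-2}tA(x,\xi)$. Then (1.2) has a maximal solution $U_\Omega$ (see §5).

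**Theorem B.** *We have $cW_F\le U_\Omega\le CW_F$ in $\Omega$.*

**Theorem C.** *Let $x\in\partial\Omega$. Then $U_\Omega(y)\to\infty$ as $y\to x$ if and only if $W_F^1(x)=\infty$. Hence (1.2) has a large solution if and only if $W_F^1=\infty$ everywhere on $\partial\Omega$.*

**Theorem D.** *Let $K$ be a compact subset of an open set $O$. Every solution in $O\setminus K$ extends to a solution in $O$ if and only if $K$ is null.*

**Theorem E.** *Let $\Omega$ be bounded and let $\mu$ be a finite signed measure on $\Omega$. Suppose that $-\operatorname{div}A(x,\nabla u)+f(u)=\mu$, $u|_{\partial\Omega}=0$, has a renormalized solution with $f(u)\in L^1(\Omega)$. Then $|\mu|(K)=0$ for every null compact set $K\subset\Omega$.*

**Corollary F.** *For the model equation (1.3), the following hold.*

1. *A large solution exists in $\Omega$ if and only if*
$$\int_0^1\left(\frac{C_{p,s}(\overline B(x,r)\setminus\Omega)}{r^{n-p}}\right)^{\frac1{p-1}}\frac{dr}r=\infty\quad\text{for every }x\in\partial\Omega .$$
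2. *A compact set $K$ is removable if and only if $C_{p,s}(K)=0$.*
3. *Let $\mu$ be a finite signed measure on a bounded domain $\Omega$. The problem $-\Delta_pu+|u|^{q-1}u=\mu$, $u|_{\partial\Omega}=0$, has a renormalized solution if and only if $|\mu|$ vanishes on all Borel sets of zero $C_{p,s}$-capacity.*

The main new tool is Lemma 1, which replaces the second integration by parts. We decompose a capacitary cutoff into scales and truncate $u$ at a different, position-dependent height on each scale.

## 2. Preliminaries

**Growth.** Put $s=q/(q-p+1)$ and $s_0=Q/(Q-p+1)>1$. Let $\Psi^*$ be the Young conjugate of the convex function $\Psi$. By (1.4), for $\tau\ge1$,
$$\tau^{\frac1{Q-p+1}}\le\frac{\kappa(\tau\lambda)}{\kappa(\lambda)}\le\tau^{\frac1{q-p+1}},\qquad \tau^{s_0}\le\frac{\Psi(\tau\lambda)}{\Psi(\lambda)}\le\tau^s. \tag{2.1}$$
Moreover,
$$\Psi(\lambda)\asymp\lambda\kappa(\lambda)^{p-1}=f(\kappa(\lambda)),\qquad \Psi^*(t^{p-1})\asymp f(t). \tag{2.2}$$
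If $k=\kappa(\lambda)$, then considering the cases $t\le k$ and $t>k$ gives
$$t^{p-1}\lambda\le f(t)+f(k),\qquad f(k)(t/k)^q\le f(t)+f(k). \tag{2.3}$$
Both $\Psi$ and $\Psi^*$ are doubling. Hence the Hardy–Littlewood maximal operator $M$ satisfies (see [KK])
$$\int\Psi(M\phi)\le C\int\Psi(|\phi|),\qquad\int\Psi^*(M\phi)\le C\int\Psi^*(|\phi|). \tag{2.4}$$

**Summation.** If $0<r_{i+1}\le r_i/2$ and $a_i\ge0$, then
$$\sum_j\Big(r_j^{p-n}\sum_{i\ge j}r_i^{n-p}a_i^{p-1}\Big)^{\frac1{p-1}}\le C\sum_ia_i, \tag{2.5}$$
because the $j$-th term is at most $C\sup_{i\ge j}2^{-c(i-j)}a_i$.

**Capacity.** The capacity increases with $K$ and decreases with $B$. It is subadditive in $K$, as one sees by taking maxima of admissible functions. The choice $\phi=Cr^{-p}\mathbf 1_{B(x,2r)}$ gives
$$w_F(x,r)\le C\kappa(r^{-p}). \tag{2.6}$$
We also have
$$w_F(x,r)\le Cw_F(y,\rho)\quad\text{if }B(x,r)\subset B(y,\rho)\text{ and }\rho\le2r. \tag{2.7}$$
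Indeed, let $\phi$ be admissible for the right side, with mean $\bar\phi$ over $B(y,2\rho)$. The part of $\phi$ outside $B(x,2r)$ contributes at most $Cr^p\bar\phi$ to $I\phi$ on $\overline B(x,r)$. So $(\phi+C\bar\phi)\mathbf 1_{B(x,2r)}$ is admissible for the left side, and Jensen's inequality gives (2.7).

**Scaling.** Given $x_0$ and $R$, put $a=\kappa(R^{-p})$. The function $\tilde u(y)=u(x_0+Ry)/a$ satisfies (1.1), or (1.2), with
$$\tilde A(y,\xi)=(R/a)^{p-1}A(x_0+Ry,a\xi/R),\qquad\tilde b=bR,\qquad\tilde f(t)=f(at)/f(a).$$
The structural constants are unchanged, and $\tilde f(1)=1$. Since $\tilde\Psi(\lambda)=a^{1-p}R^p\Psi(R^{-p}\lambda)$, the set $\tilde F=(F-x_0)/R$ satisfies
$$\tilde w_{\tilde F}(0,r)=w_F(x_0,Rr)/a. \tag{2.8}$$

**Fixed notation.** Choose $0<\delta<\min(1,p-1)$ so small that
$$\gamma:=(1+\delta)(p-1)<q,\qquad \bar p:=\frac{p\gamma}{p-1-\delta}\le\frac{np}{n-p}.$$
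Note that $\bar p>p$. Put $m=pq/(q-\gamma)$ and $H(t)=1-(1+t)^{-\delta}$. For $t\ge0$,
$$0\le H(t)\le1,\qquad 0\le tH'(t)\le1,\qquad H'(t)^{1-p}=\delta^{1-p}(1+t)^\gamma .$$
Finally, let $\psi_a$ equal $1$ on $(-\infty,a]$, equal $0$ on $[a+\frac18,\infty)$, and be linear in between.

## 3. A multiscale Caccioppoli inequality

A *multiscale family* is a finite list of pairs $(v_j,\lambda_j)$ in which $\lambda_j>0$, the function $v_j$ is positive and locally Lipschitz on $\mathbb R^n$, and $|\nabla v_j|\le\lambda_jv_j$. We associate with it
$$V=\sum v_j,\qquad h=\sum\lambda_jv_j,\qquad g=\sum\lambda_j^pv_j .$$
Then $|\nabla V|\le h$, and Hölder's inequality gives $h^p\le V^{p-1}g$. When families are joined, their functions $V,h,g$ add. The function $g$ plays the role of a derivative of $V$ of order $p$.

**Lemma 1.** *Let $\eta:\mathbb R^n\to[0,1]$ be Lipschitz with compact support in $\Omega$. Suppose that a multiscale family satisfies $V\le L$ and $|\nabla\eta|\le Lh$ on $S=\{\eta>0\}$. Let $0\le u\in W^{1,p}_{\rm loc}(\Omega)\cap L^\infty_{\rm loc}(\Omega)$, and put*
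$$J=\int|\nabla u|^{p-1}h\,\eta^{m-1}.$$
*The following hold, with constants that may also depend on $L$.*

*(a) There is $\varphi\in W^{1,p}(\Omega)$, with $0\le\varphi\le L\eta^m$ and $\varphi=0$ on $\{u=0\}$, such that for $0<\varepsilon\le c$,*
$$J\le\varepsilon\Big(\int A(x,\nabla u)\cdot\nabla\varphi+\int f(u)\eta^m\Big)+C_\varepsilon\int_S\Psi(g).$$

*(b) If $u$ is a subsolution and $b\le Lh$ on $S$, then*
$$\int_{\{\eta=1\}}\big(f(u)+|\nabla u|^{p-1}h+u^{p-1}h^p\big)\le C\int_S\Psi(g).$$

*Proof.* (a) Order the family so that $\lambda_1\le\lambda_2\le\cdots$. Put
$$g_j=\sum_{i\le j}\lambda_i^pv_i,\qquad k_j=\kappa(g_j),\qquad k=\kappa(g).$$
The ordering gives $|\nabla g_j|\le\lambda_jg_j$. By (2.1), $\log\kappa(\lambda)$ is a Lipschitz function of $\log\lambda$, so $|\nabla k_j|\le C\lambda_jk_j$. Define
$$\varphi=\eta^m\sum_jv_jH(u/k_j),\qquad e_j=\frac{H'(u/k_j)}{k_j},\qquad\mathcal E=\int|\nabla u|^p\eta^m\sum_jv_je_j .$$
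Since $H(t)$ and $tH'(t)$ are bounded,
$$\Big|\nabla\varphi-\eta^m\Big(\sum_jv_je_j\Big)\nabla u\Big|\le m\eta^{m-1}|\nabla\eta|V+C\eta^mh\le C\eta^{m-1}h .$$
Therefore
$$\mathcal E\le\Lambda\int A(x,\nabla u)\cdot\nabla\varphi+CJ. \tag{3.1}$$

On each scale, Young's inequality gives
$$\lambda_j|\nabla u|^{p-1}\eta^{m-1}\le\frac{\varepsilon}{2\Lambda}|\nabla u|^p\eta^me_j+C_\varepsilon\lambda_j^pe_j^{1-p}\eta^{m-p}. \tag{3.2}$$
Let $\theta=(\gamma-p+1)/(q-p+1)\in(0,1)$. By (2.1),
$$e_j^{1-p}\le C\big(k_j^{p-1}+u^\gamma k_j^{p-1-\gamma}\big)\le Ck^{p-1}\big(1+(u/k)^\gamma(g/g_j)^\theta\big).$$
With $g_0=0$ we have $\lambda_j^pv_j=g_j-g_{j-1}$, and
$$\sum_j(g_j-g_{j-1})g_j^{-\theta}\le\int_0^gt^{-\theta}dt=\frac{g^{1-\theta}}{1-\theta}.$$
Since $gk^{p-1}=f(k)$, we obtain a bound independent of the number of scales:
$$\sum_j\lambda_j^pv_je_j^{1-p}\le Cf(k)\big(1+(u/k)^\gamma\big).$$
Because $m-p=m\gamma/q$, Young's inequality and (2.3) give, for every $\varepsilon'>0$,
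$$f(k)(u/k)^\gamma\eta^{m-p}\le\varepsilon'f(u)\eta^m+C_{\varepsilon'}f(k).$$
Multiply (3.2) by $v_j$, sum over $j$, and integrate over $S$. Choosing $\varepsilon'$ small and using (2.2), we get
$$J\le\frac\varepsilon{2\Lambda}\mathcal E+\frac\varepsilon2\int f(u)\eta^m+C_\varepsilon\int_S\Psi(g).$$
Insert (3.1) and absorb the finite term $C\varepsilon J$. This proves (a).

(b) Testing (1.1) with $\varphi$ and with $\eta^m$ gives, respectively,
$$\int A(x,\nabla u)\cdot\nabla\varphi\le CJ,\qquad\int f(u)\eta^m\le CJ.$$
By (a) with $\varepsilon$ small, $J+\int f(u)\eta^m\le C\int_S\Psi(g)$. Finally, (2.3) gives $u^{p-1}h^p\le L^{p-1}u^{p-1}g\le C(f(u)+\Psi(g))$ on $S$. ∎

The next lemma shows that multiscale families realize the capacity. It is related to the known fact that Triebel–Lizorkin capacities do not depend on the fine index [AH, Ch. 4].

**Lemma 2.** *Let $K\subset\overline B(x_0,r)$ be compact and nonempty. Let $\phi$ be admissible for $\operatorname{cap}(K;B(x_0,2r))$, with $\int\Psi(\phi)<\infty$. Then there is a multiscale family, with all $\lambda_j\ge1/r$ and with $V$ bounded, such that*
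$$V\ge1\text{ on }K,\qquad\int\Psi(g)\le C\int\Psi(\phi),$$
$$V(x)\le Cr^{p-n}\int\phi\quad\text{if }\operatorname{dist}(x,K)\ge r/8 .$$

*Proof.* Take nested dyadic grids of half-open cubes of side $\ell_j=2^{-j}r/(16\sqrt n)$, $j\ge0$. On each cube of generation $j$, let $\alpha_j$ equal the mean of $\phi$ over the concentric ball of radius $2^{2-j}r$. Then $\alpha_j\le CM\phi$ and $\int\alpha_j\le C\int\phi$. Splitting $I\phi$ into dyadic annuli gives $1\le C\sum_j\ell_j^p\alpha_j$ on $K$.

On the cubes of generation $j$ that meet $K$, put
$$\beta_j=\max_{i\le j}\alpha_i-\max_{i<j}\alpha_i,$$
where the empty maximum is $0$. Put $\beta_j=0$ elsewhere. Then $0\le\beta_j\le\alpha_j$ and $\sum\beta_j\le CM\phi$. On $K$ we have $\alpha_j\le\sum_{i\le j}\beta_i$, and hence $1\le C\sum\ell_j^p\beta_j$.

Let $P_j(x)=\ell_j^{-n}e^{-|x|/\ell_j}$, and set
$$v_j=C_0\ell_j^p\,P_j*\beta_j,\qquad\lambda_j=1/\ell_j .$$
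Then $|\nabla v_j|\le\lambda_jv_j$. Since $\beta_j$ is constant on cubes of generation $j$, we have $P_j*\beta_j\ge e^{-\sqrt n}\beta_j$. So $\sum v_j\ge2$ on $K$ for a suitable $C_0$. By compactness, a finite partial sum exceeds $1$ on $K$. Its nonzero terms form our family.

Put $\chi=\Psi'(g)$. Since $g$ is bounded and integrable, $\int g\chi<\infty$. Using $P_j*\chi\le CM\chi$, Young's inequality and (2.4), we get
$$\int\Psi(g)+\int\Psi^*(\chi)=\int g\chi\le C\int M\phi\,M\chi\le C\int\Psi(\phi)+\int\Psi^*(\chi).$$
This is the bound on $\int\Psi(g)$.

Each $\beta_j$ is supported within distance $r/16$ of $K$. So if $\operatorname{dist}(x,K)\ge r/8$, then
$$V(x)\le C\sum_j\ell_j^{p-n}e^{-r/(16\ell_j)}\int\phi\le Cr^{p-n}\int\phi .\qquad∎$$

## 4. Proof of Theorem A

We adapt the level iteration of Kilpeläinen and Malý [KM]. For a Lipschitz cutoff $\eta$, define on $\{\eta>0\}\cap\Omega$ the measure
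$$d\nu=\big(|\nabla u|^{p-1}|\nabla\eta|+u^{p-1}|\nabla\eta|^p\big)\,dx .$$
Write $p'=p/(p-1)$ and $\Phi(z)=(1+z)^{(p-1-\delta)/p}-1$.

**Lemma 3.** *Let $u$ be a subsolution with $b\le1$, and let $B$ be a ball of radius $r\le1$. Let $\eta,\zeta$ be Lipschitz with values in $[0,1]$. Assume that $\eta$ vanishes near $F\cap\overline B$, that $\zeta$ has compact support in $B$, and that $|\nabla\zeta|\le4/r$. For $t\ge0$ and $d>0$, put $z=\eta^{p'}(u-t)_+/d$. Then*
$$\Big(r^{-n}\int(\Phi(z)\zeta)^{\bar p}\Big)^{p/\bar p}\le Cr^{-n}\int_{B\cap\{z>0\}}(1+z)^\gamma+Cd^{1-p}r^{p-n}\nu(B).$$

*Proof.* All integrals below are over $B\cap\{z>0\}$. On this set put
$$X=\eta^{p'}|\nabla u|/d,\qquad Y=p'(u-t)\eta^{p'-1}|\nabla\eta|/d .$$
Then $|\nabla z|\le X+Y$. Since $pp'=p+p'$,
$$d^{1-p}\eta^pA(x,\nabla u)\cdot\nabla z\ge cX^p-CY^p,\qquad Y^p\le Cz\,d^{1-p}u^{p-1}|\nabla\eta|^p .$$
As $zH'(z)\le1$, the second inequality gives $\int Y^pH'(z)\le Cd^{1-p}\nu(B)$. Testing (1.1) with $d^{1-p}\eta^pH(z)\zeta^p$ therefore yields
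$$\int X^pH'(z)\zeta^p\le Cd^{1-p}\nu(B)+\frac Cr\int X^{p-1}\zeta^{p-1}.$$
The last term is at most $\frac12\int X^pH'(z)\zeta^p+Cr^{-p}\int(1+z)^\gamma$. Since $(\Phi')^p\le CH'$ and $\Phi(z)^p\le(1+z)^\gamma$, it follows that
$$\int|\nabla(\Phi(z)\zeta)|^p\le Cd^{1-p}\nu(B)+Cr^{-p}\int(1+z)^\gamma .$$
Sobolev's inequality finishes the proof. ∎

Put $r_i=2^{-i}$ and $B_i=B(0,r_i)$. Fix Lipschitz cutoffs $0\le\zeta_i\le1$ with compact support in $B_i$, such that $\zeta_i=1$ on $B_{i+1}$ and $|\nabla\zeta_i|\le4/r_i$.

**Proposition 4.** *There are structural constants $\varepsilon,C>0$ with the following property. Suppose that $f(1)=1$, $b\le1$ and $\sum_{i\ge0}w_F(0,r_i)<\varepsilon$. Then every subsolution satisfies*
$$|\{x\in\Omega\cap B_N:u(x)\le C\}|\ge\tfrac12|B_N|\qquad\text{for all }N\ge3.$$

*Proof.* Fix $N$. No constant below depends on it.

**Step 1: the cutoff.** Choose $\omega_i>w_F(0,r_i)$ with $\sum\omega_i\le\varepsilon\le1$. Put
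$$K_i=F\cap\{r_{i+1}\le|x|\le r_i\}\quad(0\le i<N),\qquad K_N=F\cap\overline B_N .$$
Choose $\phi_i$ admissible for $\operatorname{cap}(K_i;B(0,2r_i))$ with $\int\Psi(\phi_i)\le r_i^{n-p}\omega_i^{p-1}$. Let $V_i,h_i,g_i$ be the functions associated with the family given by Lemma 2. Set them equal to $0$ if $K_i$ is empty or $i>N$.

Let $\bar\phi_i$ be the mean of $\phi_i$ over $B(0,2r_i)$. Jensen's inequality and (2.1) give
$$\Psi(\bar\phi_i)\le C\varepsilon^{p-1}r_i^{-p}\le C\varepsilon^{p-1}r_i^{p(s_0-1)}\Psi(r_i^{-p}).$$
Hence, outside $E_i=\{\operatorname{dist}(\cdot,K_i)<r_i/8\}$,
$$V_i\le Cr_i^p\bar\phi_i\le C\big(\varepsilon^{p-1}r_i^{p(s_0-1)}\big)^{1/s}. \tag{4.1}$$
Take $\varepsilon$ so small that the right sides sum to at most $1/16$. Then $T_i=\{V_i\ge1/8\}$ is a compact subset of $E_i$.

We have $|x|<9r_i/8$ on $E_i$, and also $|x|>3r_i/8$ if $i<N$. Consequently:

- no point lies in more than two of the sets $E_i$;
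- for $j\le N$, the ball $B_j$ meets $E_i$ only if $i\ge j-1$;
- for $i\ge1$, the set $F\cap E_i$ is covered by the $K_l$ with $|l-i|\le1$.

Define
$$\eta=\prod_{i=0}^N\psi_{1/4}(V_i).$$
This function vanishes near $F\cap\overline B_0$. On $T_i$ we have $g_i\ge r_i^{-p}/8$, so $\Psi(g_i)\ge cr_i^{-p}$ there. Thus $|T_i|\le C\varepsilon^{p-1}r_i^n$, and
$$|B_j\cap\{\eta<1\}|\le C\varepsilon^{p-1}r_j^n\qquad(j\le N). \tag{4.2}$$

**Step 2: the cost of the cutoff.** Let $S_i=\{V_i\ge1/4,\ \eta>0\}\subset E_i$. Then $|\nabla\eta|\le8\sum h_i\mathbf 1_{S_i}$ almost everywhere. For $1\le i\le N$, put
$$\eta_i=(1-\psi_{1/8}(V_i))\prod_{|l-i|\le1}\psi_{1/2}(V_l).$$
This function has compact support in $\Omega\cap T_i$ and equals $1$ on $S_i$.

Join the families with $|l-i|\le1$. On $\{\eta_i>0\}$ the joined family satisfies $V\le2$, $|\nabla\eta_i|\le16h$ and $h\ge V_i\ge1/8$. So Lemma 1(b) gives
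$$\int_{S_i}\big(|\nabla u|^{p-1}h_i+u^{p-1}h_i^p\big)\le C\sum_{|l-i|\le1}r_l^{n-p}\omega_l^{p-1}.$$
It follows that $\nu(B_j)\le C\sum_{i\ge j-2}r_i^{n-p}\omega_i^{p-1}$ for $2\le j\le N$. By (2.5),
$$\sum_{j=2}^N\big(r_j^{p-n}\nu(B_j)\big)^{\frac1{p-1}}\le C. \tag{4.3}$$

Next join all the families and add the pair $(1,1)$. Apply Lemma 1(b) with the cutoff $\zeta_0\prod_i\psi_{1/2}(V_i)$. By (4.1) and the bounded overlap of the $E_i$, we have $1+\sum V_i\le3$ on its support. Convexity with the weights $1/((i+1)(i+2))$, together with (2.1), gives
$$\int_{B_0}\Psi\Big(1+\sum g_i\Big)\le C+C\sum_i(i+2)^{2s}r_i^{n-p}\le C.$$
Since $u^\gamma\le1+f(u)$, we conclude that
$$\int_{B_1\cap\{\eta>0\}}u^\gamma\le C. \tag{4.4}$$

**Step 3: iteration.** Let $\vartheta>0$ be a small constant, fixed below independently of $\varepsilon$. We require $C\varepsilon^{p-1}\le\vartheta$ in (4.2). Starting from $t_2=0$, define
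$$y_j=\eta^{p'}(u-t_j)_+,\qquad d_j=\Big(\frac1{\vartheta r_j^n}\int y_j^\gamma\zeta_j^{\bar p}\Big)^{1/\gamma},\qquad t_{j+1}=t_j+d_j .$$
Let $3\le j\le N$. On $B_j\cap\{\eta=1,\ u>t_j\}$ we have $y_{j-1}>d_{j-1}$ and $\zeta_{j-1}=1$. This set therefore has measure at most $\vartheta r_{j-1}^n$, and it has measure zero if $d_{j-1}=0$. Together with (4.2), this gives
$$|B_j\setminus\{\eta=1,\ u\le t_j\}|\le(2^n+1)\vartheta r_j^n. \tag{4.5}$$

Suppose that $d_j>d_{j-1}/2$, and put $z=y_j/d_j$. Since $y_j\le y_{j-1}$,
$$\int_{B_j}z^\gamma\le2^{\gamma+n}\vartheta r_j^n.$$
The set $B_j\cap\{z>0\}$ is contained in the set in (4.5). Moreover, for all $z>0$,
$$z^\gamma\le\frac1{2(2^n+1)}+C\Phi(z)^{\bar p}.$$
Lemma 3 now gives
$$\vartheta=r_j^{-n}\int z^\gamma\zeta_j^{\bar p}\le\frac\vartheta2+C_*\big(\vartheta+d_j^{1-p}r_j^{p-n}\nu(B_j)\big)^{\bar p/p},$$
where $C_*$ is independent of $\vartheta$ and $\varepsilon$.

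Fix $\vartheta$ so that $C_*(2\vartheta)^{\bar p/p}<\vartheta/2$ and $(2^n+1)\vartheta\le|B_0|/2$. Then $d_j^{1-p}r_j^{p-n}\nu(B_j)\ge\vartheta$. So, whether or not $d_j>d_{j-1}/2$,
$$d_j\le\tfrac12d_{j-1}+C\big(r_j^{p-n}\nu(B_j)\big)^{\frac1{p-1}}.$$
Summing and using (4.3) and (4.4), we get $t_N\le2d_2+C\le C$. Now (4.5) with $j=N$ proves the proposition. ∎

*Proof of Theorem A.* We may assume $W_F^R(x)<\infty$. By (2.7),
$$\sum_{i\ge0}w_F(x,2^{-i}\rho)\le C_1W_F^R(x)\qquad\text{for }\rho\le R/2.$$
Define $\rho\le R/2$ by
$$\kappa(\rho^{-p})=\kappa((R/2)^{-p})+C_1W_F^R(x)/\varepsilon .$$
Rescale $B(x,\rho)$ to the unit ball. By (2.8), Proposition 4 applies. Hence, for every $N\ge3$, the set $\{y\in\Omega:u(y)\le C\kappa(\rho^{-p})\}$ fills at least half of $B(x,2^{-N}\rho)$. Both assertions follow. ∎

## 5. Proof of Theorem B

### The maximal solution

We recall the standard construction. Exhaust $\Omega$ by bounded open sets $\Omega_l\Subset\Omega_{l+1}$. The theory of monotone operators gives solutions $u_{l,k}\in k+W_0^{1,p}(\Omega_l)$ with $0\le u_{l,k}\le k$. They increase with $k$ by comparison. By Theorem A they are locally bounded, uniformly in $k$.

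Locally bounded monotone limits of solutions are solutions, by the Caccioppoli and Hölder estimates and the monotonicity of $A$. So $U_l=\lim_ku_{l,k}$ is a solution in $\Omega_l$. By comparison, it dominates every subsolution defined in $\Omega_{l+1}$. Thus $U_l$ decreases to a solution $U_\Omega$ that dominates every subsolution in $\Omega$.

If $u$ is a solution, then $u_+$ and $u_-$ are subsolutions: test with $\varphi\min(u_\pm/t,1)$ and let $t\to0$. Hence $U_\Omega$ is maximal.

Letting $R\to\infty$ in Theorem A gives $U_\Omega\le CW_F$. For the lower bound we place capacitary measures on annuli, as in [La, NV], and then estimate the loss due to absorption scale by scale.

### Wolff potentials

For a measure $\mu\ge0$, put
$$\mathbf W^\rho\mu(x)=\int_0^\rho\Big(\frac{\mu(B(x,t))}{t^{n-p}}\Big)^{\frac1{p-1}}\frac{dt}t,\qquad\mathbf M^\rho\mu(x)=\sup_{0<t<\rho}\Big(\frac{\mu(B(x,t))}{t^{n-p}}\Big)^{\frac1{p-1}},$$
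and $\mathbf W=\mathbf W^\infty$. We use two published results, only for measures with bounded density and compact support.

**(W1)** ([KM]; [PV, Thm. 2.1].) If $D$ is a ball and $v\in W^{1,p}_0(D)$ solves $-\operatorname{div}A(x,\nabla v)=\mu$, then $0\le v\le C\,\mathbf W(\mathbf 1_D\mu)$.

**(W2)** ([BNV, Prop. 2.2].) For all $\rho,t>0$ and $0<\varepsilon\le c$,
$$|\{\mathbf W^\rho\mu>3t,\ \mathbf M^\rho\mu\le\varepsilon t\}|\le Ce^{-c/\varepsilon}|\{\mathbf W^\rho\mu>t\}|.$$

Integrate (W2) against $df(t)$, use (1.4), and take $\varepsilon$ small. This gives
$$\int f(\mathbf W^\rho\mu)\le C\int f(\mathbf M^\rho\mu). \tag{5.1}$$

**Lemma 5.** *Let $K\subset\overline B(0,\rho)$ be compact, let $B=B(0,2\rho)$, and let $0<a<\operatorname{cap}(K;B)$. Every neighbourhood of $K$ contains the support of a function $0\le\mu\in C_c^\infty$ with*
$$\int\mu=a,\qquad\int_{\mathbb R^n} f(\mathbf W^\rho\mu)\le Ca .$$

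*Proof.* In $C(K)$, the convex set $\{I\phi:0\le\phi\in L^\infty(B),\ \int\Psi(\phi)\le a\}$ is disjoint from the open convex set of functions greater than $1$. By the Hahn–Banach theorem, there is a positive measure $\mu_0$ on $K$, of mass $a$, with $\int\phi\,I\mu_0\le a$ for all these $\phi$.

If $\int\Psi(\phi)=ta$ with $t>1$, apply this to $\phi/t$. It follows that $\int_B(\phi I\mu_0-\Psi(\phi))\le a$ for every bounded $\phi\ge0$. Take $\phi=(\Psi^*)'(\min(I\mu_0,k))$ and let $k\to\infty$. We obtain $\int_B\Psi^*(I\mu_0)\le a$.

Let $I^\rho$ be convolution with $|x|^{p-n}\mathbf 1_{\{|x|<\rho\}}$. Then $I^\rho\mu_0$ vanishes off $B$. By Jensen's inequality, every mollification $\mu$ of $\mu_0$ satisfies $\int_{\mathbb R^n}\Psi^*(I^\rho\mu)\le a$. Since $(\mathbf M^\rho\mu)^{p-1}\le I^\rho\mu$, the lemma follows from (2.2) and (5.1). ∎

### The lower bound

Let $0\in\Omega$. By (2.6), $W_F(0)$ is finite, and we may assume that it is positive.

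**Step 1: normalization.** For $i\ge0$, put
$$K_i=F\cap\{r_{i+1}\le|x|\le r_i\},\qquad \omega_i^{p-1}=r_i^{p-n}\operatorname{cap}(K_i;B(0,2r_i)).$$
Only finitely many $K_i$ are nonempty. If $f(1)=1$, subadditivity and (2.5)–(2.7) give
$$W_F(0)\le C_2\Big(1+\sum_i\omega_i\Big).$$
By (2.8), we can rescale so that $f(1)=1$ and $W_F(0)=10C_2$. It then suffices to prove $U_l(0)\ge c$ for every $l$ with $0\in\Omega_l$.

Now $\sum\omega_i\ge9$, so $\sum_j\omega_{i_0+8j}>1$ for some $i_0\in\{0,\dots,7\}$. For $j\ge0$, put
$$\rho_j=2^{-i_0-8j},\qquad a_j=\omega_{i_0+8j}\Big/\sum_k\omega_{i_0+8k}.$$
Then $\sum a_j=1$. Lemma 5 gives smooth $\mu_j\ge0$, supported in $\{\rho_j/4\le|x|\le2\rho_j\}\setminus\overline{\Omega_l}$, with
$$\int\mu_j=\rho_j^{n-p}a_j^{p-1},\qquad\int f(\mathbf W^{\rho_j}\mu_j)\le C\rho_j^{n-p}a_j^{p-1}.$$
Here $\mu_j=0$ if $a_j=0$. Set $\rho_{-1}=2^8\rho_0$, $a_{-1}=0$, $\mu_{-1}=0$, and
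$$\mu=\sum\mu_j,\qquad D_j=B(0,8\rho_j),\qquad G_j=\{4\rho_j<|x|<32\rho_j\}.$$
By (2.5), $\mathbf W\mu(0)\le C$.

For $0<\tau<1$, let $u\in W^{1,p}_0(D_{-1})$ solve
$$-\operatorname{div}A(x,\nabla u)+f(u)=\tau^{p-1}\mu. \tag{5.2}$$
This function is bounded and continuous. By comparison and (W1), $0\le u\le C\tau\mathbf W\mu$.

Since $\mu=0$ on $\Omega_l$, comparison in $\Omega_l\cap D_{-1}$ gives $u\le u_{l,k}$ for $k\ge\sup u$. Hence $u(0)\le U_l(0)$.

**Step 2: the absorption is of higher order in $\tau$.** Let $x\in D_j\setminus D_{j+1}$. For $t<\rho_{j+1}$, the ball $B(x,t)$ misses the supports of all $\mu_i$ with $i\ne j$. For larger $t$, it lies in $B(0,Ct)$. So $\mathbf W\mu(x)\le\mathbf W^{\rho_j}\mu_j(x)+C$, and (1.4) gives
$$\int_{D_j\setminus D_{j+1}}f(u)\le C\tau^q\big(\rho_j^{n-p}a_j^{p-1}+\rho_j^n\big)\qquad(j\ge-1). \tag{5.3}$$
The annulus $G_j$ is at distance at least $2\rho_j$ from the support of $\mu$. The same argument therefore gives
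$$f(u)\le C\tau^q\quad\text{on }G_j\qquad(j\ge0). \tag{5.4}$$
For $j\ge0$, define
$$e_j=\Big(\rho_j^{p-n}\int_{D_{j-1}}f(u)+\tau^q\rho_j^p\Big)^{\frac1{p-1}}.$$
By (5.3) and (2.5),
$$\sum_je_j\le C\tau^{q/(p-1)}. \tag{5.5}$$

**Step 3: the gain on each scale.** Let $m_j=\min_{\partial D_j}u$ for $j\ge0$, and let $m_{-1}=0$. Fix $j\ge0$, and let $v\in W_0^{1,p}(D_{j-1})$ solve $-\operatorname{div}A(x,\nabla v)=f(u)$. By comparison, $u\ge m_{j-1}-v$ in $D_{j-1}$.

On $\{5\rho_j<|x|<31\rho_j\}$, (W1) gives $v\le C_3e_j$. Here we use (5.4) for radii below $\rho_j$, and the total mass of $f(u)$ on $D_{j-1}$ for larger radii. So on this annulus
$$z:=u-m_{j-1}+C_3e_j\ge0,\qquad0\le\operatorname{div}A(x,\nabla z)\le C\rho_j^{-p}e_j^{p-1}.$$
Put
$$Z_j=\min_{\partial D_j}z+e_j=m_j-m_{j-1}+(C_3+1)e_j,$$
so that $Z_j\ge e_j$.

Apply Serrin's Harnack inequality with bounded right-hand side [Se] along a chain of balls in the annulus. It gives $z\le CZ_j$ on $\{6\rho_j\le|x|\le20\rho_j\}$. Caccioppoli's inequality then gives
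$$\int_{\{8\rho_j<|x|<16\rho_j\}}|\nabla u|^p\le C\rho_j^{n-p}Z_j^p .$$
Test (5.2) with a standard cutoff equal to $1$ on $D_j$ and supported in $B(0,16\rho_j)$. We obtain
$$\tau^{p-1}\rho_j^{n-p}a_j^{p-1}\le\int_{D_{j-1}}f(u)+C\rho_j^{n-p}Z_j^{p-1}\le C\rho_j^{n-p}Z_j^{p-1}.$$
Thus $c\tau a_j\le Z_j$.

Sum over $j$. The differences $m_j-m_{j-1}$ telescope, and $m_j\to u(0)$. By (5.5),
$$c\tau\le u(0)+C\tau^{q/(p-1)}.$$
Since $q>p-1$, a sufficiently small structural constant $\tau$ gives $u(0)\ge c\tau/2$. This proves Theorem B. ∎

## 6. Consequences

### Proof of Theorem C

If $W_F^1(x)<\infty$, then Theorem A gives $\liminf_{y\to x}U_\Omega(y)<\infty$.

If $W_F^1(x)=\infty$, use (2.7) with $B(x,r)\subset B(y,2r)$ for $r\ge|x-y|$. Theorem B gives
$$U_\Omega(y)\ge c\int_{|x-y|}^1w_F(x,r)\frac{dr}r\longrightarrow\infty\qquad(y\to x).$$
By maximality, a large solution exists exactly when $U_\Omega$ is large. ∎

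### Cutoffs for null sets

Let $K\subset\overline B(x_0,r)$ be nonempty and null. Choose admissible $\phi_l$ with $\int\Psi(\phi_l)\to0$. By Jensen's inequality, $\int\phi_l\to0$.

Lemma 2 gives families with $V_l\ge1$ on $K$ and $\int\Psi(g_l)\to0$. For large $l$, the set $T_l=\{V_l\ge1/8\}$ is a compact subset of $B(x_0,2r)$. On $T_l$ we have $g_l\ge r^{-p}/8$, and hence $1+g_l\le C_{r,f}\Psi(g_l)$.

The functions $\eta_l=\psi_{1/4}(V_l)$ vanish near $K$ and equal $1$ off $T_l$. Since $h_l^p\le V_l^{p-1}g_l$,
$$|T_l|\to0,\qquad\int|\nabla\eta_l|^p\le C\int_{T_l}g_l\to0. \tag{6.1}$$
In particular, $|K|=0$.

### Proof of Theorem D

Let $K$ be null, and let $u$ be a solution in $O\setminus K$. Theorem A, applied to $u_\pm$, gives $|u(x)|\le C\kappa(R^{-p})$ whenever $B(x,R)\subset O$. So $u$ is bounded near $K$.

Let $0\le\zeta\in C_c^\infty(O)$. Testing with $u(\eta_l\zeta)^p$ and using (6.1) shows that $u\eta_l\zeta$ is bounded in $W^{1,p}$. Hence $u\in W^{1,p}_{\rm loc}(O)$. Testing with $\eta_l\zeta$ and letting $l\to\infty$ shows that $u$ is a solution in $O$.

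If $K$ is not null, then (2.7) shows that $W_K>0$ everywhere. By Theorem B, $U_{\mathbb R^n\setminus K}>0$. If its restriction to $O\setminus K$ extended across $K$, we would obtain a nonzero solution in all of $\mathbb R^n$. This contradicts $U_{\mathbb R^n}=0$. ∎

### Proof of Theorem E

We use the following properties of renormalized solutions [DMOP, §2].

- We have $|\nabla u|^{p-1}\in L^1(\Omega)$, and the equation holds in distributions.
- The truncations $u^t=\max(-t,\min(u,t))$ belong to $W_0^{1,p}(\Omega)$.
- There is $M_0<\infty$ such that, for all large $t$ and all $\varphi\in W^{1,p}_0(\Omega)\cap L^\infty(\Omega)$,
$$\Big|\int A(x,\nabla u^t)\cdot\nabla\varphi\Big|\le M_0\|\varphi\|_\infty. \tag{6.2}$$

By a finite covering, we may assume that $K\subset\overline B(x_0,r)$ with $B(x_0,2r)\subset\Omega$. Take the families constructed above. Apply Lemma 1(a) to $(u^t)_+$ and to $(u^t)_-$, with the cutoff $(1-\psi_{1/8}(V_l))\psi_{1/2}(V_l)$.

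The corresponding test function $\varphi$ has zero gradient almost everywhere on $\{(u^t)_\pm=0\}$. So (6.2) bounds the first integral in Lemma 1(a). Letting $t\to\infty$, we obtain
$$\int|\nabla u|^{p-1}|\nabla\eta_l|\le C\varepsilon\big(M_0+\|f(u)\|_{L^1}\big)+C_\varepsilon\int\Psi(g_l).$$
Since $\varepsilon$ is arbitrarily small, the left side tends to $0$ as $l\to\infty$.

Let $O$ be open with $K\subset O\subset\Omega$. Choose $\zeta\in C_c^\infty(O)$ with $0\le\zeta\le1$ and $\zeta=1$ on $K$. Testing the equation with the Lipschitz function $\zeta(1-\eta_l)$ and using (6.1), we find
$$\int\zeta(1-\eta_l)\,d\mu\to0.$$
Hence $|\mu(K)|\le|\mu|(O\setminus K)$. Shrinking $O$ gives $\mu(K)=0$.

The same holds for every compact subset of $K$. By the Hahn decomposition and inner regularity, $|\mu|(K)=0$. ∎

### Proof of Corollary F

Here $\Psi(\lambda)=\lambda^s/s$. Recall that
$$C_{p,s}(K)=\inf\{\|\phi\|_s^s:\phi\ge0,\ G_p*\phi\ge1\text{ on }K\}.$$
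The Bessel kernel $G_p$ is integrable and satisfies $G_p(x)\le C|x|^{p-n}$, with the reverse bound on bounded sets [AH].

Let $K\subset\overline B(x,r)$ be compact. The reverse bound gives
$$C_{p,s}(K)\le C\operatorname{cap}(K;B(x,2r)),$$
with a constant that is uniform for $r\le1$ and finite for every $r$.

Conversely, suppose that $G_p*\phi\ge1$ on $K$ and $\|\phi\|_s^s\le c_0r^{n-p}$. We have
$$\|G_p\mathbf 1_{\{|y|\ge r\}}\|_{s/(s-1)}\le Cr^{(p-n)/s}.$$
So, if $c_0$ is small, the part of $\phi$ outside $B(x,2r)$ contributes at most $1/2$ to $G_p*\phi$ on $K$. Then $C\phi\mathbf 1_{B(x,2r)}$ is admissible for our capacity. Hence
$$\operatorname{cap}(K;B(x,2r))\le C\,C_{p,s}(K)\qquad\text{if }C_{p,s}(K)<c_0r^{n-p}.$$

These two inequalities show that $K$ is null exactly when $C_{p,s}(K)=0$. If the integral in assertion 1 converges, then $r^{p-n}C_{p,s}(F\cap\overline B(x,r))\to0$ as $r\to0$, by monotonicity of the capacity. So that integral and $W_F^1(x)$ converge or diverge together.

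Assertions 1 and 2 now follow from Theorems C and D. In assertion 3, necessity follows from Theorem E and inner regularity. Sufficiency is the existence theorem of [BNV, Thm. 1.1]. ∎
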